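# Weak mixing of typical time changes and suspensions over an arbitrary base

Claude

*Autonomous unpublished manuscript*

**Abstract.** A time change keeps the orbits of an ergodic flow, but it can create or destroy Koopman eigenfunctions. Nontrivial time changes need not be weakly mixing. We show that they are almost surely weakly mixing along every line: if a bounded function $\varphi$ of mean zero is not a measurable coboundary, then the time change by $f+t\varphi$ is weakly mixing for almost every $t$. We then prove that over *every* interval exchange of genus at least two satisfying Keane's condition, and for every ergodic measure, almost every translation flow is weakly mixing. Avila and Forni proved this over almost every interval exchange. Our proof uses no Lyapunov exponents, and it also applies to piecewise translations in any dimension and to deformations of $\mathbb R^d$-actions.

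## 1. Introduction

Ergodicity of a flow depends only on its orbits and its null sets, whereas its spectrum also depends on the speed along the orbits. The problem of describing this dependence goes back to Kolmogorov [17], who considered time changes of linear flows on tori. In several classes of examples there is a dichotomy: a time change is either trivial, meaning that it comes from a coboundary, or weakly mixing. This holds for special flows over rotations whose roofs have regularly decaying Fourier coefficients [10], and for a dense class of time changes of Heisenberg nilflows [3]. For Liouville linear flows, weak mixing is generic in the sense of Baire [8].

The dichotomy is false in general. Analytic time changes of linear flows can have mixed spectrum [9], and they can have eigenvalues unrelated to those of the original flow [12]. This leaves the question of whether it holds for almost every time change of an arbitrary ergodic flow. The difficulty is that the eigenvalue is unknown. Excluding one candidate for almost every parameter does not exclude uncountably many.

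The best-known instance concerns translation flows. These are special flows over interval exchanges, described by a vector $\lambda$ of lengths and a vector $h$ of heights. Avila and Forni [2] proved that in genus at least two they are weakly mixing for almost every pair $(\lambda,h)$, using the positivity of the second Lyapunov exponent of the Kontsevich–Zorich cocycle [11]. Avila and Leguil [4] showed that for each fixed $h$ the exceptional $\lambda$ have positive Hausdorff codimension. Arana-Herrera, Chaika and Forni [1] showed that on each fixed surface almost every direction is weakly mixing, unless the surface has an affine map to the circle.

All three results discard a set of interval exchanges. They leave open whether weak mixing is typical over a prescribed interval exchange, whose renormalization orbit may diverge or have no Lyapunov exponents. The closest statement of that kind known to us is Boshernitzan's [6], which concerns the maps induced by an ergodic interval exchange on subintervals.

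In this paper we answer both questions affirmatively. We first show that, for any ergodic system, the unknown eigenvalue is a countably-valued, piecewise Lipschitz function of the remaining parameters. This allows us to exclude all eigenvalues at once, provided that one member of the family is not a coboundary. We then find such a member over every interval exchange of higher genus satisfying Keane's condition.

## 2. Assumptions and statement of main results

**Assumption 1.** $G$ is $\mathbb Z^d$ or $\mathbb R^d$, and $(T_s)_{s\in G}$ is a measurable, measure-preserving, ergodic action on a standard probability space $(X,\mu)$.

**Cocycles.** Write $e(t)=\exp(2\pi it)$. A *cocycle* is a continuous map $c:G\to L^1(\mu;\mathbb R)$ such that $c(s+s')=c(s)+c(s')\circ T_s$. Its *mean* $m(c)\in\mathbb R^d$ is defined by $\int c(s)\,d\mu=m(c)\cdot s$.

We call $c$ a *coboundary* if $c(s)=w\circ T_s-w$ for a measurable real function $w$, which need not be integrable. We call $c$ *resonant* if there is a measurable $u$ with $|u|=1$ and
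$$u\circ T_s=e(c(s))\,u\quad\text{a.e., for every }s\in G. \tag{1}$$
The resonant cocycles form an additive group $\mathcal E$.

**Time changes.** Let $d=1$. A function $f\in L^\infty(\mu)$ generates a cocycle $c_f$, by integration along orbits if $G=\mathbb R$, and by the Birkhoff sums $S_Nf$ if $G=\mathbb Z$. We call $f$ a coboundary if $c_f$ is one.

Suppose that $\operatorname{ess\,inf}f>0$. For $G=\mathbb R$, let $T^f$ be the flow that takes time $c_f(s)(x)$ to go from $x$ to $T_sx$. For $G=\mathbb Z$, let $T^f$ be the special flow under $f$. It is standard that $T^f$ is ergodic, that adding a coboundary to $f$ does not change its isomorphism class, and that $\xi\in\mathbb R$ is an eigenvalue exactly when $\xi c_f\in\mathcal E$. Thus $T^f$ is weakly mixing if and only if no nonzero multiple of $c_f$ is resonant.

**Theorem 1.** *Let Assumption 1 hold with $d=1$. Let $f,\varphi\in L^\infty(\mu)$ satisfy $\operatorname{ess\,inf}f>0$ and $\int\varphi\,d\mu=0$, and let $J$ be the interval of those $t$ for which $\operatorname{ess\,inf}(f+t\varphi)>0$. If $\varphi$ is a coboundary, the flows $T^{f+t\varphi}$, $t\in J$, are all isomorphic. Otherwise, $T^{f+t\varphi}$ is weakly mixing for almost every $t\in J$.*

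Up to a linear rescaling of time, this covers every line through $f$. The exceptional set can have Hausdorff dimension one (Section 8.1).

**Corollary 2.** *Let Assumption 1 hold with $d=1$. Let $\mathcal B$ be a Fréchet space that embeds continuously in $L^\infty(\mu)$ and contains the constants, and let $\mathcal B_+$ consist of its elements with positive essential infimum. Either every element of $\mathcal B$ is a constant plus a coboundary, or the set of $f\in\mathcal B_+$ for which $T^f$ is not weakly mixing is both meagre and shy in the sense of [14].*

**Interval exchanges.** Let $\pi$ be an irreducible permutation of $n$ letters. Let $T$ be the corresponding exchange of the subintervals $I_1,\dots,I_n$ of $I=[0,1)$, with lengths $\lambda\in\mathbb R^n_+$. It translates $I_i$ by $\delta_i$, where $\delta=\Omega\lambda$. Here $\Omega$ is the antisymmetric matrix whose entry $\Omega_{ij}$, for $i<j$, is $1$ if $\pi(i)>\pi(j)$ and $0$ otherwise.

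The space $H(\pi)=\Omega\mathbb R^n$ has dimension $2g$, where $g$ is the genus of $\pi$. We identify $h\in\mathbb R^n$ with the function equal to $h_i$ on $I_i$. Translation flows are the special flows $T^h$ with $h\in H(\pi)\cap\mathbb R^n_+$.

**Assumption 2.** The genus $g$ is at least two, and $T$ satisfies Keane's condition: the forward orbits of the left endpoints of $I_2,\dots,I_n$ are infinite and pairwise disjoint.

**Theorem 3.** *Let Assumption 2 hold, and let $\mu$ be any ergodic invariant probability measure of $T$. Then the special flow $T^h$ over $(T,\mu)$ is weakly mixing for almost every $h\in H(\pi)\cap\mathbb R^n_+$.*

Geometrically, take any translation surface of genus at least two without vertical saddle connections, and perturb only the imaginary parts of its periods. Almost every such perturbation has a vertical flow that is weakly mixing for each of its ergodic measures. The genus hypothesis is necessary, since in genus one the flows are linear flows on a torus.

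**Piecewise translations.** Let $X\subset\mathbb R^k$ be a bounded Borel set, partitioned into Borel sets $X_1,\dots,X_n$. Let $T:X\to X$ be a bijection that translates $X_i$ by $\delta_i\in\mathbb R^k$, and let $\mu$ be an ergodic measure with $p_i=\mu(X_i)>0$. We again regard vectors as step functions.

Call a subspace $H\subset\mathbb R^n$ *admissible* if it is spanned by integer vectors, contains a positive vector, and contains the $k$ coordinates of the displacement $x\mapsto Tx-x$. For example, $\mathbb R^n$ is admissible. Set
$$r(H)=\dim_{\mathbb Q}\{h\cdot p:h\in H\cap\mathbb Q^n\}.$$

**Theorem 4.** *If $H$ is admissible and $r(H)\ge k+2$, then $T^h$ is weakly mixing for almost every positive $h\in H$. In particular, if $k+2$ of the numbers $p_i$ are rationally independent, this holds for almost every $h\in\mathbb R^n_+$.*

**Actions of higher rank.** The preceding results rest on the following one.

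**Theorem 5.** *Let Assumption 1 hold. Let $V$ be a finite-dimensional space of cocycles, let $V_0=V\cap\ker m$, and let $A:\mathbb R^d\to V$ be a linear map with $m\circ A$ invertible. Suppose that some element of $V_0$ is not a coboundary. Then, for almost every linear map $B:\mathbb R^d\to V_0$,*
$$(A+B)\xi\notin\mathcal E\quad\text{for all }\xi\in\mathbb R^d\setminus\{0\}.$$
*In particular, if $d=1$, almost every $c\in V$ has no nonzero resonant multiple.*

Now let $G=\mathbb R^d$. Let $V_0$ be a finite-dimensional space of everywhere-defined cocycles of mean zero that are $C^1$ in $s$ with bounded derivative. For small $B\in V_0^d$, the map $s\mapsto F(s,x)=s+B(s,x)$ is a bi-Lipschitz diffeomorphism. The rule $T^B_{F(s,x)}x=T_sx$ then defines a *deformed action* with the same orbits, which preserves the measure $\det D_sF(0,x)\,d\mu(x)$.

**Corollary 6.** *If some element of $V_0$ is not a coboundary, then $T^B$ is weakly mixing for almost every small $B\in V_0^d$.*

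Shape deformations of tilings of finite local complexity have this form, up to a linear map [7, 16]. Earlier results on their typical weak mixing [7, 20, 21] assume a substitution or random substitution structure.

**Outline of the paper.** Section 3 recalls the facts on translation surfaces that we need. Section 4 describes the resonant cocycles, and Section 5 proves Theorems 1 and 5 and their corollaries. Section 6 proves Theorem 4 and reduces Theorem 3 to a remaining case, which Section 7 treats. Section 8 contains examples and a discussion.

## 3. Overview of interval exchanges and translation surfaces

Let Assumption 2 hold. Every forward orbit of $T$ is then dense [15]. The facts in the next paragraph are standard [22, 24].

**Suspension.** There is a translation surface $(S,\omega)$ of genus $g$, without vertical saddle connections, on which $I$ is a horizontal segment and $T$ is the return map of the vertical flow. Let $\gamma_i$ be the loop that follows a leaf from $I_i$ until its first return and closes up along $I$. These loops generate $H_1(S;\mathbb Z)$. The map
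$$b\mapsto h_b=(b(\gamma_1),\dots,b(\gamma_n))$$
is an isomorphism from $H^1(S;\mathbb R)$ onto $H(\pi)$, defined over $\mathbb Q$. It sends $[\operatorname{Re}\omega]$ to $-\delta$, and $[\operatorname{Im}\omega]$ to the vector of return times. In particular, $H(\pi)$ is admissible.

**Changing the transverse foliation.** Let $\mathcal F$ be an oriented measured foliation on $S$ with singular set $\Sigma$. Minsky and Weiss [18, Theorem 1.1] proved that a class in $H^1(S,\Sigma;\mathbb R)$ which is positive on all cycles carried by $\mathcal F$ is represented by a measured foliation of the same type, everywhere transverse to $\mathcal F$.

Our vertical foliation has no closed leaves or saddle connections. The cycles it carries therefore come from finite $T$-invariant measures $\nu$, and the pairing of such a cycle with $b$ is $\int h_b\,d\nu$. Their theorem takes the following form.

**Proposition 7** (Minsky–Weiss). *Suppose that $\int h_b\,d\nu>0$ for every $T$-invariant probability measure $\nu$. Then $S$ has a translation structure $\omega'$ with the same vertical measured foliation as $\omega$, and with $[\operatorname{Im}\omega']=\pm b$.*

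## 4. Resonant cocycles

Assumption 1 holds throughout this section.

### 4.1 A distance along orbits

For a cocycle $c$, define
$$D(c)=\sup_{s\in G}\|e(c(s))-1\|_{L^2}.$$
Clearly $D(-c)=D(c)$ and $D(c+c')\le D(c)+D(c')$. Each term in the supremum depends continuously on $c(s)\in L^1$. Hence $D$ is lower semicontinuous on any finite-dimensional space of cocycles, and so is $f\mapsto D(c_f)$ on $L^\infty$.

We will twice use the following fact. If a group of unitary operators moves a unit vector by at most a constant less than $1$, then it has a nonzero invariant vector. Indeed, the element of least norm in the closed convex hull of the orbit is invariant and nonzero.

The next lemma is a covering argument familiar from the theory of eigenvalue groups [13].

**Lemma 8.** *Let $V$ be a linear space of cocycles, and put $K=\{c\in V:D(c)\le1/4\}$. There are countably many $c_j\in V$ such that $V\cap\mathcal E=\bigcup_j(c_j+K)$.*

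*Proof.* For $c\in K$, the operators $u\mapsto e(-c(s))\,u\circ T_s$ form a unitary group that moves the constant $1$ by at most $1/4$. A nonzero invariant vector satisfies (1) and has constant modulus by ergodicity. Thus $K\subset\mathcal E$.

For each $c\in V\cap\mathcal E$, choose a solution $u_c$ of (1). Since $L^2$ is separable, there are countably many $c_j\in V\cap\mathcal E$ such that every $u_c$ lies within $1/8$ of some $u_{c_j}$. The quotient $u=u_c/u_{c_j}$ solves (1) for $c-c_j$, and $\|u-1\|_{L^2}\le1/8$. Hence
$$D(c-c_j)=\sup_s\|u\circ T_s-u\|_{L^2}\le1/4.\qquad\square$$

The following is a form of a theorem of Moore and Schmidt [19]. We include a proof.

**Lemma 9.** *If $D(tc)\le1/2$ for all $|t|\le\varepsilon$, where $\varepsilon>0$, then $c$ is a coboundary.*

*Proof.* Let $G$ act unitarily on $L^2(X\times\mathbb R)$ by
$$U_s\Psi(x,y)=\Psi(T_sx,\,y+c(s)(x)).$$
Take $\Psi(x,y)=\psi(y)$, where $\|\psi\|_{L^2}=1$ and $\hat\psi$ is supported in $[-\varepsilon,\varepsilon]$. By Plancherel's theorem,
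$$\|U_s\Psi-\Psi\|^2=\int|\hat\psi(t)|^2\,\|e(tc(s))-1\|_{L^2}^2\,dt\le1/4.$$
So there is a nonzero invariant vector $\Psi_0$. The function $x\mapsto\int|\Psi_0(x,y)|^2dy$ is invariant, hence equal to a constant $a>0$. Let $w(x)$ be the least median of the probability density $|\Psi_0(x,\cdot)|^2/a$. Invariance of $\Psi_0$ gives $w\circ T_s=w+c(s)$. $\square$

### 4.2 Behavior near the origin

A small cocycle with a relatively large mean accumulates a phase of half a turn before its fluctuations become visible. The next lemma makes this precise. We use the maximum norm on $\mathbb R^d$.

**Lemma 10.** *Let $V$ be a finite-dimensional normed space of cocycles. For every $\kappa>0$ there is $\rho(\kappa)>0$ such that*
$$c\in V,\quad\|c\|<\rho(\kappa),\quad D(c)\le1\quad\Longrightarrow\quad|m(c)|\le\kappa\|c\|.$$

*Proof.* Let $\mathbf e_1,\dots,\mathbf e_d$ be the standard basis. The ergodic theorem for $T_{\mathbf e_j}$ shows that $c(N\mathbf e_j)/N$ converges in $L^1$ as $N\to\infty$. The limit is invariant under all of $G$, because
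$$c(N\mathbf e_j)\circ T_s-c(N\mathbf e_j)=c(s)\circ T_{N\mathbf e_j}-c(s)$$
is bounded in $L^1$. It therefore equals $m_j(c)$. As $V$ is finite-dimensional, there are numbers $\varepsilon_N\to0$ such that
$$\|c(N\mathbf e_j)-Nm_j(c)\|_{L^1}\le\varepsilon_NN\|c\|\qquad(c\in V).$$

Suppose that the lemma fails. Then for some $\kappa$ and $j$ there is a sequence of cocycles $c\to0$ with $D(c)\le1$ and $|m_j(c)|>\kappa\|c\|$. Put $N=\lceil1/(2|m_j(c)|)\rceil$. Along the sequence, $N\to\infty$, $N|m_j(c)|\to1/2$, and $N\|c\|$ stays bounded. Consequently
$$D(c)\ge\|e(c(N\mathbf e_j))-1\|_{L^1}\ge|e(Nm_j(c))-1|-2\pi\varepsilon_NN\|c\|\longrightarrow2,$$
a contradiction. $\square$

### 4.3 Lipschitz graphs

Let $V$ be a finite-dimensional space of cocycles, let $V_0=V\cap\ker m$, and let $A:\mathbb R^d\to V$ be linear with $m\circ A=\mathrm{id}$. Write $(v,\xi)$ for $v+A\xi$, where $v\in V_0$. Fix a norm on $V_0$, and set $\|(v,\xi)\|=\max(|v|,|\xi|)$.

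**Proposition 11.** *The set $V\cap\mathcal E$ is a countable union of graphs of Lipschitz maps $\zeta_j:Z_j\to\mathbb R^d$, defined on compact sets $Z_j\subset V_0$. If some element of $V_0$ is not a coboundary, then every $Z_j$ has Lebesgue measure zero in $V_0$.*

*Proof.* The set $K$ in Lemma 8 is closed. We can therefore write $V\cap\mathcal E$ as a countable union of compact pieces, each of diameter less than $\rho(1/2)$ and contained in a translate of $K$. Any two points $(v,\xi)$ and $(v',\xi')$ of one piece satisfy
$$D(v-v',\xi-\xi')\le1/2. \tag{2}$$
Lemma 10 gives $|\xi-\xi'|\le\frac12\max(|v-v'|,|\xi-\xi'|)$, and hence $|\xi-\xi'|\le\frac12|v-v'|$. So each piece is the graph of a Lipschitz map $\zeta_j$ on a compact set $Z_j$. A second application of Lemma 10 shows that, for every $\kappa>0$,
$$|\zeta_j(v)-\zeta_j(v')|\le\kappa|v-v'|\quad\text{whenever }|v-v'|<\rho(\kappa). \tag{3}$$

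The union $Z=\bigcup_jZ_j$ is the projection of the group $V\cap\mathcal E$ to $V_0$, so it is a subgroup. Suppose that it has positive measure. By Steinhaus's theorem it contains a neighborhood of $0$, and thus $Z=V_0$.

Fix $v\in V_0$. The closed sets $\{t:tv\in Z_j\}$ cover $\mathbb R$, so by Baire's theorem one of them contains a nondegenerate interval. On this interval, $t\mapsto\zeta_j(tv)$ has zero derivative by (3), and is therefore constant. By (2), $D((t-t')v)\le1/2$ for all $t,t'$ in the interval. Lemma 9 now shows that $v$ is a coboundary. Since $v$ was arbitrary, this proves the second claim. $\square$

## 5. Proof of Theorems 1 and 5 and Corollaries 2 and 6

**Proof of Theorem 5.** After a linear change of the variable $\xi$, we may assume that $m\circ A=\mathrm{id}$. Then $(A+B)\xi=(B\xi,\xi)$. The set of pairs $(B,\xi)$ with $\xi\ne0$ and $(B\xi,\xi)\in\mathcal E$ is $\sigma$-compact, and hence so is the set of exceptional $B$.

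By Proposition 11, if $B$ is exceptional, then there are indices $j,i$ and a point $v\in Z_j$ with $\zeta_j(v)_i\ne0$ and $B\zeta_j(v)=v$. Fix $j$, $i$ and the columns $B\mathbf e_l$ for $l\ne i$. The remaining column must be
$$B\mathbf e_i=\frac1{\zeta_j(v)_i}\Big(v-\sum_{l\ne i}\zeta_j(v)_l\,B\mathbf e_l\Big).$$
The right side is a locally Lipschitz map from the null set $\{v\in Z_j:\zeta_j(v)_i\ne0\}\subset V_0$ into $V_0$. Its image is therefore null. Fubini's theorem and a countable union over $j$ and $i$ prove the first claim.

If $d=1$, the cocycles with a nonzero resonant multiple form a $\sigma$-compact set that is invariant under nonzero scalings. It meets the affine hyperplane $A1+V_0$ in a null set, so it is null in $V$. $\square$

**Proof of Theorem 1.** The case of a coboundary was noted in Section 2. Otherwise, apply Theorem 5 with $V=\operatorname{span}(c_f,c_\varphi)$ and $A\xi=\xi c_f$. The maps $B$ are then $\xi\mapsto\xi tc_\varphi$, for $t\in\mathbb R$. $\square$

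**Proof of Corollary 2.** Suppose that $\varphi\in\mathcal B$ has mean zero and is not a coboundary. Let $\mathcal N\subset\mathcal B_+$ be the exceptional set. By Theorem 1, it meets every line parallel to $\varphi$ in a null set.

By Lemma 8, $\{f\in\mathcal B:c_f\in\mathcal E\}$ is a countable union of closed sets $C_j$. Thus $\mathcal N$ is the intersection of $\mathcal B_+$ with the union of the closed sets
$$\{f:\xi f\in C_j\text{ for some }\xi\in[1/q,q]\},\qquad j,q\in\mathbb N.$$
So $\mathcal N$ is Borel, and it is shy because it is null on these lines. For the same reason, none of the closed sets has an interior point in $\mathcal B_+$. Hence $\mathcal N$ is meagre. $\square$

**Proof of Corollary 6.** Let $A\xi$ be the cocycle $s\mapsto\xi\cdot s$, and put $V=V_0\oplus A\mathbb R^d$. An eigenfunction of $T^B$ with eigenvalue $\xi$ can be chosen to satisfy its equation everywhere on an invariant set of full measure. That equation is (1) for the cocycle $\xi\cdot F=A\xi+\xi\cdot B$. By Theorem 5, for almost every $B$ there is no eigenvalue $\xi\ne0$. Finally, $T^B$ is ergodic because it has the same orbits as $T$. $\square$

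## 6. Step functions over piecewise translations

To apply Theorem 5, we need a step function of mean zero that is not a coboundary. If there were none, the transfer functions would have an absolutely continuous joint distribution. They would also determine the point $x$ affinely, and this bounds their number.

**Proposition 12.** *Let $T$ be a piecewise translation in $\mathbb R^k$ as in Section 2, and let $H$ be admissible. If every $h\in H$ with $h\cdot p=0$ is a coboundary, then $r(H)\le k+1$.*

*Proof.* Write $r=r(H)$ and $q=\dim H$. We may assume that $r\ge2$. Choose a basis $h^1,\dots,h^q$ of $H$, consisting of integer vectors, such that

- $h^1$ is positive;
- $h^1\cdot p,\dots,h^r\cdot p$ are rationally independent;
- $h^j\cdot p=0$ for $j>r$.

Put $\theta_j=(h^j\cdot p)/(h^1\cdot p)$. The vectors $h^j-\theta_jh^1$, $2\le j\le q$, form a basis of $H\cap p^\perp$. By hypothesis there are Borel functions $w_j$ with
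$$w_j\circ T-w_j=h^j-\theta_jh^1\quad\text{a.e.}$$
For $j>r$ the right side is integer-valued. Then $w_j$ is a.e. constant modulo $1$, so it takes countably many values off a null set.

Let $w=(w_2,\dots,w_r)$ and $\theta=(\theta_2,\dots,\theta_r)$. Consider the discrete tower $\{(x,i):0\le i<h^1(x)\}$ over $T$. The map $(x,i)\mapsto w(x)-i\theta$ sends the tower transformation to the translation by $-\theta$ on $\mathbb R^{r-1}/\mathbb Z^{r-1}$. This translation is uniquely ergodic, so the normalized tower measure is sent to Haar measure. Restricting to the base, we conclude that the distribution of $w$ is absolutely continuous on $\mathbb R^{r-1}$.

Each coordinate of $Tx-x$ belongs to $H$ and has mean zero, so it is a linear combination of the functions $w_j\circ T-w_j$. By ergodicity, $x$ is a.e. an affine function of $w_2(x),\dots,w_q(x)$. Choose a Borel set $Y$ of positive measure on which this identity holds and $w_{r+1},\dots,w_q$ are constant. There is then an affine map $L:\mathbb R^{r-1}\to\mathbb R^k$ such that $x=L(w(x))$ for all $x\in Y$.

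The Borel set
$$R=\{z\in\mathbb R^{r-1}:L(z)\in Y,\ w(L(z))=z\}$$
contains $w(Y)$, so it has positive Lebesgue measure. Moreover, $L$ is injective on $R$. If $r-1>k$, then $L$ is constant along all lines in some direction, and each of these lines meets $R$ at most once. This would make $R$ null by Fubini's theorem. Hence $r-1\le k$. $\square$

**Proof of Theorem 4.** Apply Proposition 12, and then the last assertion of Theorem 5 with $V=\{c_h:h\in H\}$. $\square$

**Reduction of Theorem 3.** Since all forward orbits are dense, $\mu$ is nonatomic and has full support. The homeomorphism $x\mapsto\mu[0,x)$ conjugates $T$ to an interval exchange with the same permutation, which again satisfies Keane's condition. We may therefore assume that $\mu$ is Lebesgue measure, so that $p=\lambda$.

We have $H(\pi)\cap\mathbb Q^n=\Omega\mathbb Q^n$ and $(\Omega v)\cdot\lambda=-v\cdot\delta$. Hence $r(H(\pi))$ is the rank of the group generated by $\delta_1,\dots,\delta_n$. If this rank were at most one, all orbits would be finite. If it is at least three, Theorem 4 applies with $k=1$. It remains to treat rank two.

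## 7. Interval exchanges of rank two

In this section, Assumption 2 holds, Lebesgue measure is ergodic, and the $\delta_i$ generate the group $\mathbb Z\ell_1\oplus\mathbb Z\ell_2$. Such interval exchanges are closely related to rotations; see [5]. There are classes $b_1,b_2\in H^1(S;\mathbb Z)$ such that
$$[\operatorname{Re}\omega]=-\ell_1b_1-\ell_2b_2,\qquad\delta=\ell_1h_{b_1}+\ell_2h_{b_2}. \tag{4}$$

### 7.1 A branched cover of the torus

**Lemma 13.** *The integrals $\int h_{b_2}\,d\nu$, over all invariant probability measures $\nu$, are nonzero and have the same sign.*

*Proof.* Write $h=h_{b_2}$. By (4), $T^Nx\in x+\ell_2S_Nh(x)+\ell_1\mathbb Z$. The points $T^Nx$ are distinct and lie in $[0,1)$. Therefore the integer sequence $(S_Nh(x))_{N\ge0}$ takes each value at most $C=\lfloor1/|\ell_1|\rfloor+1$ times. In particular it is not $o(N)$, and so no ergodic measure gives $h$ mean zero.

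Suppose that two ergodic measures give means of opposite signs. Choose points $x_\pm$ with $S_Nh(x_\pm)\to\pm\infty$.

For $y\in\mathbb Z+\frac12$, count the indices $j<N$ for which $y$ lies between $S_jh(x)$ and $S_{j+1}h(x)$. This number of crossings is at most $2C\|h\|_\infty$. Choose $x$, $N$ and $y$ that maximize it.

Suppose that $S_Nh(x)>y$. The points with the same first $N$ symbols as $x$ form a nondegenerate interval, which contains some forward iterate $x'$ of $x_-$. The sums $S_jh(x')$ agree with $S_jh(x)$ for $j\le N$, and they tend to $-\infty$. They thus cross $y$ once more, contradicting maximality. If $S_Nh(x)<y$, use $x_+$ instead.

This proves the claim for ergodic measures, and the ergodic decomposition gives it in general. $\square$

By Proposition 7, there is a translation structure $\omega'$ with the same vertical measured foliation and $[\operatorname{Im}\omega']=\pm b_2$. By (4), its periods lie in the lattice $\Gamma\subset\mathbb C$ generated by $\ell_1$ and one of $\ell_2\pm i$. Integrating $\omega'$ gives a branched cover
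$$P:S\to M=\mathbb C/\Gamma.$$
Since $\ell_1$ and $\ell_2$ are rationally independent, $\Gamma$ contains no nonzero vertical vector.

By a *thick part* of $S$ we mean a set $W=P^{-1}\big(M\setminus\bigcup_i\operatorname{int}\Delta_i\big)$, where the $\Delta_i$ are finitely many disjoint closed discs whose interiors contain all the branch values.

### 7.2 Coboundaries and thick parts

The next lemma is a variant of Veech's criterion [23] that allows branch points to collide under renormalization.

**Lemma 14.** *Given finitely many classes $b\in H^1(S;\mathbb Z)$ for which $h_b$ is a coboundary, there is a thick part $W$ such that all of them vanish on $H_1(W)$.*

*Proof.* For $t>0$, put $\omega_t=e^t\operatorname{Re}\omega'+ie^{-t}\operatorname{Im}\omega'$, and let $\Gamma_t$ be the corresponding image of $\Gamma$. The area form and the covolume do not depend on $t$.

Every nonzero vector of $\Gamma$ becomes arbitrarily long as $t\to\infty$, so no vector remains shortest forever. There are thus arbitrarily large times at which $\Gamma_t$ has two independent shortest vectors. At such a time their length is at least the square root of the covolume. By compactness, we can choose $t_N\to\infty$ along which the tori $\mathbb C/\Gamma_{t_N}$ converge, together with their branch values.

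It follows that there is $a>0$ with the following property. For all large $N$, the torus $\mathbb C/\Gamma_{t_N}$ has systole greater than $4a$, and it contains disjoint closed discs of radius $2a$ such that every branch value lies within $a$ of a center. Let $W_N$ be the associated thick part. In the metric of $\omega_{t_N}$, every point of $W_N$ is the center of an embedded flat square of side $a$, with horizontal and vertical sides. We show that each of the given classes vanishes on $H_1(W_N)$ for all large $N$.

Fix such a class $b$. Let $\hat S\to S$ be the associated $\mathbb Z$-cover, possibly disconnected, with deck transformation $\tau$. The preimage of $I$ is $I\times\mathbb Z$, and the return map to it is $(x,j)\mapsto(Tx,j+h_b(x))$.

Write $h_b=w\circ T-w$. By ergodicity, we may take $w$ to be integer-valued. The function $j-w(x)$ is invariant under the return map. It extends to a measurable function $U:\hat S\to\mathbb Z$ that is constant on almost every vertical leaf and satisfies $U\circ\tau=U+1$.

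Let $\psi_s$ be the horizontal flow of $\omega'$, lifted to $\hat S$. The set $\{U\circ\psi_s\ne U\}$ is $\tau$-invariant. Let $\eta(s)$ be the area of its projection to $S$. Translations are continuous in measure on each flat chart, so $\eta(s)\to0$ as $s\to0$.

Let $z\in\hat S$ lie over $W_N$, and let $Q(z)$ be the lifted square centered at $z$. On $Q(z)$, the function $U$ a.e. depends only on the horizontal coordinate $y\in[0,a]$. Since $Q(z)$ projects injectively to $S$, for $|s|\le a$ we have
$$a\cdot\operatorname{Leb}\{y:\ y,\,y+s\in[0,a],\ U(y+s)\ne U(y)\}\le\eta(e^{-t_N}s).$$
Integrating in $s$, we find that the proportion of pairs $(y,y')\in[0,a]^2$ with $U(y)\ne U(y')$ is at most
$$2a^{-2}\sup_{|s|\le ae^{-t_N}}\eta(s).$$
For large $N$ this is less than $1/10$, uniformly in $z$. Then $U$ takes a single value $j(z)$ on more than $9/10$ of $Q(z)$.

Squares with nearby centers overlap in more than half their area, so $j$ is locally constant on the preimage of $W_N$. Also, $j\circ\tau=j+1$. A lift of a loop $\gamma\subset W_N$ joins some $z$ to $\tau^{b(\gamma)}z$, and it follows that $b(\gamma)=0$. $\square$

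### 7.3 The homology of a thick part

**Lemma 15.** *For every thick part $W$, the image $\Lambda$ of $H_1(W;\mathbb Q)$ in $H_1(S;\mathbb Q)$ has dimension at least three.*

*Proof.* Suppose that $\dim\Lambda\le2$. Each component of $W$ is a finite unbranched cover of the torus with the discs removed, so its rational homology maps onto $H_1(M;\mathbb Q)$. Thus $\dim\Lambda=2$, and $P_*$ is injective on $\Lambda$.

The boundary circles of $W$ lie in the kernel of $P_*$. They are therefore null-homologous in $S$, and each of them separates $S$. Moreover, each component of $W$ has positive genus, since its homology is not generated by its boundary circles.

The intersection form on $H_1(W;\mathbb Q)$ factors through $\Lambda$, and its rank is twice the total genus of $W$. Hence $W$ is connected and has genus one.

Let $q$ be the number of discs. The Euler characteristic of $W$ equals $-q\deg P$, and it also equals minus the number of boundary circles. So there are $q\deg P$ boundary circles, each of which maps with degree one.

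No component of $P^{-1}(\Delta_i)$ has more than one boundary circle. Otherwise, since $W$ is connected, those circles would not separate $S$. Every such component therefore maps with degree one. Thus $P$ is unbranched and $S$ is a torus, contrary to $g\ge2$. $\square$

**Proof of Theorem 3.** By Section 6, we may assume that the rank is two. Suppose that every $h\in H(\pi)$ with $h\cdot\lambda=0$ is a coboundary.

The homomorphism $b\mapsto h_b\cdot\lambda$ on $H^1(S;\mathbb Z)$ has an image of rank two, so its kernel has rank $2g-2$. By Lemma 14, a basis of this kernel vanishes on the homology of some thick part $W$. The image of $H_1(W;\mathbb Q)$ in $H_1(S;\mathbb Q)$ then has dimension at most two, contradicting Lemma 15.

Hence some element of $H(\pi)$ of mean zero is not a coboundary. Theorem 5, applied to $V=\{c_h:h\in H(\pi)\}$, completes the proof. $\square$

## 8. Examples and discussion

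### 8.1 An exceptional set of full dimension

We show that Theorem 1 admits no general bound on the Hausdorff dimension of the exceptional set.

Put $n_j=2^{j^2}$ for $j\ge1$. For sufficiently large distinct primes $q_j$, there are functions $w_j:\mathbb Z/q_j\mathbb Z\to[0,n_j]$ with the following properties. Consecutive values differ by at most $2^{-j}$. The function equals $0$ on one arc and $n_j$ on another arc of the same length. These two arcs cover all but a proportion $4^{-j}$ of the points.

Let $T$ add $1$ to every coordinate of $X=\prod_j\mathbb Z/q_j\mathbb Z$. It is ergodic for Haar measure. Define
$$\varphi(x)=\sum_j\big(w_j(x_j+1)-w_j(x_j)\big).$$
This function is continuous, has mean zero, and satisfies $|\varphi|\le1$.

Choose $N$ so that adding $N$ carries the first arc of $\mathbb Z/q_j\mathbb Z$ onto the second. The $j$th term of $S_N\varphi$ then equals $n_j$ with probability at least $1/3$, and is nonpositive with probability at least $1/3$. It is independent of the other terms, so $\mu\{|S_N\varphi|<n_j/2\}\le2/3$. The Birkhoff sums are thus not tight, and $\varphi$ is not a coboundary.

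Now let $t\in(0,1)$ satisfy $\sum_j\operatorname{dist}(tn_j,\mathbb Z)<\infty$. By the Borel–Cantelli lemma, $u(x)=\prod_je(tw_j(x_j))$ converges almost everywhere. It satisfies $u\circ T=e(1+t\varphi)u$, so $T^{1+t\varphi}$ has the eigenvalue $1$.

The condition on $t$ holds if, for all large $j$, its binary digits vanish in positions $j^2+1,\dots,j^2+\lceil2\log_2j\rceil$. These positions have density zero. The exceptional set therefore has Hausdorff dimension one in every subinterval of $(0,1)$.

### 8.2 Discussion

**The threshold in Theorem 4.** The number $k+2$ cannot be lowered. Project the unit cube of $\mathbb R^{k+1}$ along a positive direction with rationally independent coordinates. The linear flow on the torus induces an exchange of the projections of the $k+1$ upper faces. Their measures are rationally independent, so $r(\mathbb R^{k+1})=k+1$. A line in the given direction crosses each family of faces at a constant rate, up to a bounded error. Hence every step function of mean zero is a coboundary, and no suspension is weakly mixing.

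**The role of renormalization.** If the lengths are rationally independent and Lebesgue measure is ergodic, then $r(H(\pi))=2g$, and Section 7 is not needed. Together with the ergodicity of almost every interval exchange [22], Sections 4–6 thus give a short proof of the Avila–Forni theorem for flows. Renormalization gives more over a typical interval exchange, namely a bound on the Hausdorff dimension of the exceptional heights [2, Appendix A]. We do not obtain such a bound over every interval exchange. The exceptional heights are always dense, since rational height vectors give eigenvalues.

**Interval exchanges themselves.** Weak mixing of the map $T$ is a property of the single roof function $h=(1,\dots,1)$. Our results concern almost every roof function, and they make no claim about that property.
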